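\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem*{mt}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Robust Lagrangian chaos and exponential mixing\\ for steady flows with finitely many Fourier modes}
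\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a fluid on the three-dimensional torus driven by a deterministic, time-independent force. Among the steady incompressible fields invariant under a certain group of twelve isometries, we find a non-empty open set whose Lagrangian flows have a positive top Lyapunov exponent almost everywhere and mix passive scalars exponentially fast. Consequently, both properties hold for some trigonometric polynomials, and for the Navier--Stokes system with a suitable steady force acting on finitely many Fourier modes. Without symmetry, they persist in finite codimension. The proof rests on an abstract criterion for exponential mixing that allows the return time to be singular and the strong foliations to be non-differentiable.
\end{abstract}

\tableofcontents

\section{Introduction}

A very simple velocity field can move fluid particles in an unpredictable way. Proving that this happens on a set of positive volume is difficult. On the torus, it has been done for random fields, and for deterministic fields built specially for the purpose. We exhibit steady flows for which it happens \emph{robustly}, so that it survives, for example, a truncation of the Fourier series.

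\subsection{Lagrangian chaos}

Let $v$ be a smooth solution of the Navier--Stokes system on $\T^3=\R^3/2\pi\Z^3$,
\begin{equation}\label{NS}
\p_tv-\nu\Delta v+\langle v,\nabla\rangle v+\nabla p=F(x),\qquad \operatorname{div}v=0,\qquad \int_{\T^3}v\,\dd x=0 ,
\end{equation}
or any other smooth divergence-free field. Its Lagrangian flow $\phi^t$ is defined by $\p_t\phi^t=v(t,\phi^t)$, $\phi^0=\mathrm{Id}$. The flow is \emph{chaotic} if there is $\lambda_+>0$ such that
\begin{equation}\label{chaos}
\lim_{t\to\infty}\frac1t\log|D_x\phi^t|=\lambda_+\qquad\text{for a.e. }x\in\T^3 .
\end{equation}
It is \emph{exponentially mixing} if there are $C,\gamma>0$ such that every passive scalar $\rho\in H^1$ of zero mean satisfies
\begin{equation}\label{mix}
\|\rho\circ(\phi^t)^{-1}\|_{H^{-1}}\le Ce^{-\gamma t}\|\rho\|_{H^1},\qquad t\ge0 .
\end{equation}

Nersesyan, Zhang and Zhou~\cite{NZZ24} proved Lagrangian chaos for the 2D system with a bounded random force acting on a few Fourier modes. We keep the force finite-dimensional and remove the randomness, together with all dependence on time. Steady planar flows are integrable, so this has to be done in dimension three.

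\subsection{Main result in the symmetric case}

Let $G$ be the group of isometries of $\T^3$ generated by
$$
(x_1,x_2,x_3)\mapsto(x_2,x_3,x_1),\qquad (x_1,x_2,x_3)\mapsto(\pi-x_1,-x_2,x_3+\pi).
$$
It is isomorphic to the alternating group $A_4$ and comes from the crystallographic group $P2_13$. Let $\cX_G$ be the space of smooth, divergence-free, $G$-equivariant vector fields, with the $C^\infty$ topology. Such fields have zero mean. An example is the ABC flow $(\sin x_2+\cos x_3,\ \sin x_3+\cos x_1,\ \sin x_1+\cos x_2)$.

\begin{mt}
There is a non-empty open set $\cU\subset\cX_G$ such that the flow of every $u\in\cU$ satisfies \eqref{chaos} and \eqref{mix}.

Moreover, for any $\nu>0$ there is a non-empty open set $\mathcal F_\nu\subset\cX_G$ of forces with the following property. For $F\in\mathcal F_\nu$, the system \eqref{NS} has a stationary solution in $\cU$, and the Lagrangian flow of every global smooth solution, symmetric or not, satisfies \eqref{chaos} and \eqref{mix}, with $\lambda_+$ and $\gamma$ depending only on $F$ and $\nu$.

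Both $\cU$ and $\mathcal F_\nu$ contain trigonometric polynomials.
\end{mt}

Global smooth solutions exist for all smooth data that are $H^1$-close to the stationary solution. The symmetry can be replaced by $32$ scalar conditions (Corollary~\ref{C:codim}).

The theorem has three limitations. The number of modes is not explicit, and nothing is claimed about the ABC flow itself. The Reynolds number is small for $F\in\mathcal F_\nu$, which we use only to make the stationary solution attracting. Finally, the 2D problem with time-periodic forcing is not addressed.

\subsection{Related literature on Lagrangian chaos}

For the stochastic Navier--Stokes system, chaos and exponential mixing were established in \cite{BBS22a,BBS22b} with non-degenerate white noise and in \cite{CR24} with degenerate white noise. Chaos with bounded degenerate noise is the result of \cite{NZZ24} recalled above.

The deterministic question goes back to Arnold~\cite{Arn65} and to the numerical study of ABC flows~\cite{DFG86}. Smooth volume-preserving systems with non-zero exponents were constructed by Katok~\cite{Kat79} on surfaces, and by Hu, Pesin and Talitskaya~\cite{HPT04} for flows; see also~\cite{BT19}. A Lipschitz time-periodic exponential mixer on $\T^2$ is given in~\cite{ELM25}. The closest result is that of Jiang and Zhang~\cite{JZ26}, who recently constructed a $C^\infty$ steady exponentially mixing flow on $\T^3$. We claim no novelty for the existence of a single smooth example. What is new is the persistence under perturbation. To our knowledge, no divergence-free trigonometric polynomial on $\T^3$ was previously known to have a positive Lyapunov exponent almost everywhere.

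The usual source of persistence is uniform hyperbolicity, which is unavailable because $\T^3$ carries no Anosov flow. For the same reason, some constraint on the perturbations is necessary, at least in the $C^1$ topology~\cite{BR08}. For volume-preserving Anosov flows in dimension three, robust exponential mixing was proved by Tsujii~\cite{Tsu18} and Tsujii--Zhang~\cite{TZ23}. Their theorems do not apply to our fields, which have equilibria of two different indices.

\subsection{Ideas of the proof}

\noindent{\bf A model flow.} The rotation axes of $G$ form a link $L$, whose complement is the mapping torus of a hyperbolic toral automorphism with four fixed points removed. Near a removed periodic orbit we exchange the roles of the two angular coordinates. The suspension flow then extends smoothly to $L$, which becomes a union of saddle-foci and one-dimensional connections. The flow off $L$ is a lift of that of Birman and Williams~\cite{BW83}. The exchange is a variant of Fried's surgery~\cite{Fri83}, made volume-preserving in the spirit of~\cite{KL96}. Heteroclinic knots of this kind also occur in Pinsky's work on the Lorenz system~\cite{Pin23}.

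\medskip\noindent{\bf Persistence.} A symmetric field is automatically tangent to $L$. For any nearby field tangent to $L$, the return map is a Lipschitz-small perturbation of the automorphism, with conical singularities. In logarithmic coordinates, a whole passage near $L$ has bounded derivatives, however long it lasts. This yields a coding with bounded distortion, which we express in cross coordinates, as in~\cite{PY09}.

\medskip\noindent{\bf Exponential mixing.} We use Dolgopyat's method~\cite{Dol98}. The temporal distance of a small rectangle is its area times a \emph{twist}, a sum of mixed derivatives of the return time (cf.~\cite{FH03}). The twist fluctuates, and it is very large for orbits that come close to $L$. As in~\cite{TZ23}, we therefore adapt the scale of the argument to the orbit. A large deviation estimate shows that deep passages spoil only a small proportion of the steps.

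\medskip
Section~\ref{S:2} recalls some facts on countable shifts, and Section~\ref{S:3} proves the abstract criterion. Section~\ref{S:4} states a more general version of the Main Theorem and deduces the latter from it. The model is constructed in Section~\ref{S:5}, and the hypotheses of the criterion are verified in Section~\ref{S:6}.

\subsubsection*{Notation}
The letters $C,c$ denote positive constants that may change from line to line, and $a\asymp b$ means $cb\le a\le Cb$. For a compact interval $I$, we write $\min|I|$ and $\max|I|$ for the extreme values of $|s|$, $s\in I$.

\section{Background on countable shifts}\label{S:2}

Let $\cA$ be a countable alphabet, $\Omega=\cA^\Z$, $\Omega_+=\cA^{\{0,1,\dots\}}$, and let $\sigma$ be the shift. We write $(\zeta|\xi)\in\Omega$ for the sequence with past $\zeta$ and future $\xi\in\Omega_+$, and $\varphi_n=\sum_{j<n}\varphi\circ\sigma^j$. A word $w$ has length $|w|$, and $[w]$ is the set of sequences whose future begins with $w$. The longest common prefix of $\xi$ and $\xi'$ is $\xi\wedge\xi'$. The space $C^\vartheta$ consists of the bounded functions on $\Omega_+$ with $|\psi(\xi)-\psi(\xi')|\le C\vartheta^{|\xi\wedge\xi'|}$, and its norm is $\|\cdot\|_\vartheta$.

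A map on $\Omega$ is \emph{locally H\"older} if, for some $\vartheta<1$ and all $k\ge0$, its values at sequences that agree in positions $-k,\dots,k$ are $C\vartheta^k$-close. An invariant probability measure $m$ is \emph{Gibbs} if, for some locally H\"older $\varphi$,
$$
\mu(w):=m([w])\asymp e^{\varphi_{|w|}(\omega)},\qquad\omega\in[w].
$$
We use the following standard facts \cite[Ch.~2]{MU03}, \cite{AD01}, where $\vartheta$ is any number close enough to~$1$.

\begin{theorem}\label{T:gibbs}
A Gibbs measure $m$ is ergodic, and $\mu(ww')\asymp\mu(w)\mu(w')$. The conditional probability $g_w(\xi)$ that the past ends with $w$, given the future $\xi$, satisfies
\begin{equation}\label{gibbs}
g_w(\xi)\asymp\mu(w),\qquad |g_w(\xi')/g_w(\xi)-1|\le C\vartheta^{|\xi\wedge\xi'|}.
\end{equation}
The operator $\cL\psi(\xi)=\sum_ag_a(\xi)\psi(a\xi)$ is the adjoint of $\psi\mapsto\psi\circ\sigma$ in $L^2(\Omega_+,m)$.

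Let $R^+:\Omega_+\to\R$ have an exponential moment and be uniformly $\vartheta$-H\"older on the cylinders $[a]$, $a\in\cA$. Then $\cL_s\psi:=\cL(e^{-sR^+}\psi)$ is an analytic family of operators on $C^\vartheta$ for small $|\re s|$, and $\cL_0$ is quasi-compact. For $b\in\R$, either $\cL_{ib}$ has spectral radius less than $1$, or $e^{-ibR^+}\psi=\alpha\,\psi\circ\sigma$ for some $\psi\in C^\vartheta$ and $\alpha\in\mathbb C$ with $|\psi|=|\alpha|=1$.
\end{theorem}

\section{Abstract result}\label{S:3}

\subsection{Formulation}

Let $\phi^t$ be the flow of a smooth vector field on a closed manifold, preserving a probability measure $\vol$. We make four hypotheses.

\begin{description}
\item[(H$_1$) Coding.] \emph{There are a Gibbs measure $m$ on $\Omega$, a locally H\"older map $\pi$ from $\Omega$ to the manifold, and a locally H\"older function $R\ge c>0$, such that $\phi^{R(\omega)}\pi(\omega)=\pi(\sigma\omega)$. The map $(\omega,t)\mapsto\phi^t\pi(\omega)$, $0\le t<R(\omega)$, sends the normalized measure $m\otimes\dd t$ to $\vol$.}

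\item[(H$_2$) Tails.] \emph{With $\ell(a):=\log(1/\mu(a))$, we have $\mu(w)\le C4^{-|w|}$, $R(\omega)\le C(1+\ell(\omega_0))$, and $\sum_a\mu(a)^{1-t_0}<\infty$ for some $t_0\in(0,1)$.}

\item[(H$_3$) Twist.] \emph{To each word $w=b_1\dots b_n$ there corresponds a non-empty compact interval $I(w)$, with $I(\emptyset)=\{0\}$, such that}
\begin{gather}
I(ww')\subset I(w)+I(w')+[-C_0,C_0],\qquad \max|I(w)|\le C/\mu(w),\label{add}\\
\operatorname{length}I(w)\le C\sum_{k=1}^n\frac{2^{-k}+2^{k-n}}{\mu(b_k)}.\label{osc}
\end{gather}
\emph{Moreover, $I(w_*)\subset[C_0+1,\infty)$ for some word $w_*$.}
\end{description}

Fix two symbols $a_0,a_1$, let $\bar\zeta=\dots a_0a_0$, and set
$$
\chi(\zeta|\xi):=\sum_{j\ge0}\big(R(\sigma^j(\zeta|\xi))-R(\sigma^j(\bar\zeta|\xi))\big),\qquad R^+:=R-\chi+\chi\circ\sigma .
$$
By Sinai's lemma, $\chi$ is bounded and H\"older, and $R^+$ depends only on the future. We put
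$$
M(v):=\mu(v)\,(1+\max|I(v)|).
$$

\begin{description}
\item[(H$_4$) Temporal distance.] \emph{For all words $v,w$ and all $\xi,\xi'\in[v]$,}
\begin{equation}\label{up}
|R^+_{|w|}(w\xi)-R^+_{|w|}(w\xi')|\le CM(v).
\end{equation}
\emph{If $w_0,w_1$ have length $n$ and end with $a_0,a_1$ respectively, then $\Theta(\xi):=R_n^+(w_1\xi)-R_n^+(w_0\xi)$ satisfies, for non-empty $v$,}
\begin{equation}\label{low}
|\Theta(\xi)-\Theta(\xi')|\ge\mu(v)\,(c\min|I(v)|-C),\qquad\xi\in[va_0],\ \xi'\in[va_1].
\end{equation}
\end{description}

\begin{theorem}\label{T:abs}
Under Hypotheses \emph{(H$_1$)--(H$_4$)}, there are $C,\gamma>0$ such that, for all $C^1$ functions $\Phi,\Psi$ with $\int\Phi\,\dd\vol=0$,
\begin{equation}\label{corr}
\Big|\int\Phi\circ\phi^t\,\Psi\,\dd\vol\Big|\le Ce^{-\gamma t}\|\Phi\|_{C^1}\|\Psi\|_{C^1},\qquad t\ge0 .
\end{equation}
\end{theorem}

\subsection{Good words and the adapted scale}

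By (H$_2$) and \eqref{gibbs}, we can fix $A$ so large that $\ell^+:=\max(\ell-A,0)$ satisfies
\begin{equation}\label{expmom}
\sup_\xi\sum_ag_a(\xi)e^{t_0\ell^+(a)}\le e^{t_0/4}.
\end{equation}
Let $K\ge1$ be an integer parameter; the constants $C,c$ below do not depend on it. A word $b_1\dots b_l$ is \emph{heavy} if $\sum_i\ell^+(b_i)>K+l/2$. A word is \emph{good} if none of its prefixes or suffixes is heavy.

\begin{lemma}\label{L:LD}
For large $K$ there is $c_K>0$ with the following property. For every $N\ge1$, with $m$-probability at least $1-e^{-c_KN}$, fewer than $N/K^2$ positions of $\xi_0\dots\xi_{N-1}$ belong to heavy subwords of it.
\end{lemma}

\begin{proof}
By \eqref{expmom} and Chebyshev's inequality, $q$ given disjoint intervals of total length $l$ all carry heavy words with probability at most $e^{-t_0qK-t_0l/4}$. Any finite family of intervals has a disjoint subfamily covering half of its union. So the exceptional event produces such intervals with $l\ge N/(2K^2)$. Summing over all families, we bound its probability by
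$$
e^{-t_0N/(16K^2)}\Big(1+e^{-t_0K}\sum_{l\ge1}e^{-t_0l/8}\Big)^N .
$$
For large $K$, this is exponentially small in $N$.
\end{proof}

For $w=b_1\dots b_n$, \eqref{add} gives $\max|I(w)|\le C\sum_k1/\mu(b_k)$, and (H$_2$) gives $\mu(w)/\mu(b_k)\le C4^{-n}$. Hence $M(w)\le C2^{-|w|}$. Using \eqref{add} again and $\mu(v)\le M(v)$, we get
\begin{equation}\label{Mcontr}
M(vw)+M(wv)\le C\big(\mu(v)M(w)+M(v)\mu(w)\big)\le C2^{-|w|}M(v).
\end{equation}
The quantity $M$ may drop abruptly when one symbol is added, so we regularize it. For $\Lambda\ge2$, let
$$
D(v):=\max_{v'}\Lambda^{-(|v|-|v'|)}M(v'),
$$
where $v'$ runs over the subwords of $v$, including $v$ and $\emptyset$. From the definition and \eqref{Mcontr},
\begin{equation}\label{D}
\Lambda^{-|w|}D(v)\le D(vw),\,D(wv)\le C2^{-|w|}D(v),\qquad D(v)\ge\max\big(M(v),\Lambda^{-|v|}\big).
\end{equation}

\begin{lemma}\label{L:UNI}
There are $\Lambda\ge2$, an integer $C_1$, and a finite set $\cA_0\subset\cA$, all independent of $K$, with the following property. For $n>2K$, let $\Theta$ be defined as in \emph{(H$_4$)} with $w_i=a_0^{n-2K-1}a_ia_0^{2K}$. Then for every good word $v$ there is a word $q=q(v)$ over $\cA_0$, with $|q|\le C_1K$, such that
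$$
|\Theta(\xi)-\Theta(\xi')|\ge e^{-C_1K}D(v),\qquad\xi\in[vqa_0],\ \xi'\in[vqa_1].
$$
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $p=a_0^{2K}$. Since $v$ is good, its $l$-th symbol from either end satisfies
\begin{equation}\label{symb}
1/\mu\le e^{A+K+l/2}.
\end{equation}
As $e^{1/2}<2$ and $e^K<2^{2K}$, \eqref{osc} shows that the intervals $I(pvpw_*^k)$, $k\ge0$, have length at most a constant $C_2$ independent of $v,K,k$. By (H$_3$), $I(w_*^k)\subset[k,\infty)$.

Fix $T\ge\max(1,C_2)$ so large that $cT\ge2C$ for the constants in \eqref{low}, and fix $k\ge2T+C_2+C_0$. If $\min|I(pvp)|<T$, then $\min|I(pvpw_*^k)|\ge T$ by \eqref{add}. Thus, for $q=p$ or $q=pw_*^k$, the word $\tilde v=pvq$ satisfies $\min|I(\tilde v)|\ge T$. Consequently $\min|I(\tilde v)|\ge\frac13(1+\max|I(\tilde v)|)$.

The last $2K$ terms of $R_n^+(w_i\xi)$ do not depend on $i$. We may therefore apply \eqref{low} to the words $a_0^{n-2K-1}a_i$ and to $p\xi\in[\tilde va_0]$, $p\xi'\in[\tilde va_1]$. This gives $|\Theta(\xi)-\Theta(\xi')|\ge cM(\tilde v)$.

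\emph{Step 2.} We compare $M(\tilde v)$ with $D(v)$. Let $v=wv'w'$ and $l=|w|+|w'|$. Since $v$ is good, $\mu(pw)$ and $\mu(w'q)$ are at least $e^{-C(K+l)}$. Hence $\mu(v')\le e^{C(K+l)}\mu(\tilde v)$ and, by \eqref{add},
$$
\min|I(v')|\le\max|I(\tilde v)|+e^{C(K+l)}.
$$
By \eqref{osc} and \eqref{symb}, the length of $I(v')$ is at most $e^{C(K+l)}$. Therefore $M(v')\le e^{C_3(K+l)}M(\tilde v)$. Choosing $\Lambda=\max(2,e^{C_3})$, we obtain $D(v)\le e^{C_3K}M(\tilde v)$.
\end{proof}

\subsection{Decay of the twisted operators}

By (H$_2$), \eqref{up} and $M(v)\le C2^{-|v|}$, Theorem~\ref{T:gibbs} applies to $R^+$.

\begin{proposition}\label{P:dolg}
For any $\vartheta$ close to $1$, there are $C,\gamma>0$ such that
$$
\|\cL_{ib}^n\psi\|_{L^2}\le C|b|^Ce^{-\gamma n}\|\psi\|_\vartheta,\qquad |b|\ge1,\ n\ge0 .
$$
\end{proposition}

\begin{proof}
\emph{Step 1: the cone.} Choose $\alpha\in(0,1]$ with $\vartheta\le\Lambda^{-\alpha}$, so that $\vartheta^{|v|}\le D(v)^\alpha$. Set
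$$
\delta(\xi,\xi'):=E\,\big(|b|D(\xi\wedge\xi')\big)^\alpha .
$$
By \eqref{gibbs} and \eqref{up}, we can fix $E\ge1$ such that, whenever $\delta=\delta(\xi,\xi')\le1$, every word $w$ satisfies
\begin{equation}\label{tenth}
|g_w(\xi')/g_w(\xi)-1|\le\delta/10,\qquad|b|\,|R^+_{|w|}(w\xi)-R^+_{|w|}(w\xi')|\le\delta/10 .
\end{equation}
We call a pair $(\psi,\Gamma)$ \emph{admissible} if $|\psi|\le\Gamma$, $\Gamma>0$, and
$$
|\psi(\xi)-\psi(\xi')|\le\delta\,\Gamma(\xi),\qquad|\Gamma(\xi)-\Gamma(\xi')|\le\delta\,\Gamma(\xi)\qquad\text{whenever }\delta\le1 .
$$
The pair $(\psi,\|\psi\|_\vartheta)$ is admissible. Let $n_0=C_4K$, where the integer $C_4$ is large and independent of $K$. By \eqref{D}, $\delta(w\xi,w\xi')\le\delta(\xi,\xi')/10$ if $|w|=n_0$.

Let $(\psi,\Gamma)$ be admissible, and let $\beta:\Omega_+\to[\frac12,1]$ satisfy
\begin{equation}\label{beta}
|\beta(w\xi)-\beta(w\xi')|\le\delta(\xi,\xi')/10\quad\text{for }|w|=n_0,\qquad|\cL_{ib}^{n_0}\psi|\le\cL^{n_0}(\beta\Gamma).
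\end{equation}
Then $(\cL_{ib}^{n_0}\psi,\cL^{n_0}(\beta\Gamma))$ is admissible. Indeed, by \eqref{tenth}, the term of index $w$ in either sum changes between $\xi$ and $\xi'$ by at most
$$
\big((1+\delta/10)^3-1\big)\,g_w(\xi)\Gamma(w\xi)\le\delta\,g_w(\xi)(\beta\Gamma)(w\xi).
$$

\emph{Step 2: cancellation.} Let $w_0,w_1,\Theta$ be as in Lemma~\ref{L:UNI} with $n=n_0$. By \eqref{up}, there is $\e\in(0,1)$, independent of $K$, such that $b\Theta$ varies by at most $1$ on $[v]$ whenever $|b|D(v)\le\e$. The \emph{stopping word} of $\xi$ is its shortest prefix $v$ with $|b|D(v)\le\e$. By \eqref{D},
$$
|b|D(v)>\e/\Lambda,\qquad 1\le|v|\le C\log(2|b|).
$$
Let $v$ be a good stopping word, and put $Z_j=[vq(v)a_j]$ and $\kappa=e^{-C_1K}\e/\Lambda$. By Lemma~\ref{L:UNI},
\begin{equation}\label{phase}
\kappa\le|b|\,|\Theta(\xi)-\Theta(\xi')|\le1,\qquad\xi\in Z_0,\ \xi'\in Z_1 .
\end{equation}
If $C_4$ is large, then $\delta(w_i\xi,w_i\xi')\le\kappa/16$ for $\xi,\xi'\in[v]$. Set
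$$
z_i(\xi)=g_{w_i}(\xi)e^{-ibR^+_{n_0}(w_i\xi)}\psi(w_i\xi),\qquad\Gamma_i(\xi)=g_{w_i}(\xi)\Gamma(w_i\xi).
$$
We claim that, for some $\eta=\eta(K)>0$, there are $i,j\in\{0,1\}$ such that
\begin{equation}\label{cancel}
|z_0+z_1|\le(1-\eta)\Gamma_i+\Gamma_{1-i}\qquad\text{on }Z_j .
\end{equation}
If $|z_i|\le\Gamma_i/2$ at some point of $[v]$, then $|z_i|\le3\Gamma_i/4$ on $[v]$, and the claim holds. Otherwise, the argument of each $\psi(w_i\,\cdot)$ varies by at most $\kappa/4$ on $[v]$. By \eqref{phase}, $\arg(z_1/z_0)$ then changes by an amount between $\kappa/2$ and $2$ from any point of $Z_0$ to any point of $Z_1$. So, on one of the sets $Z_j$, it stays at distance at least $\kappa/4$ from $2\pi\Z$. On that set,
$$
|z_0+z_1|\le|z_0|+|z_1|-c\kappa^2\min(|z_0|,|z_1|).
$$
Each $\Gamma_i$ is constant on $[v]$ up to a bounded factor, and $|z_i|>\Gamma_i/2$. This gives \eqref{cancel}, with $i$ the index of the smaller $\Gamma_i$ at some point of $[v]$.

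Write $Z(v)$ for the set $Z_j$ so chosen, and $\mathcal Z$ for the union of the $Z(v)$ over all good stopping words. Put $\beta=1-\eta$ on the corresponding sets $w_iZ(v)$, and $\beta=1$ elsewhere. If $\beta(w\xi)\ne\beta(w\xi')$, then $\xi\wedge\xi'$ is a prefix of some $vq(v)$, and \eqref{D} bounds $\delta(\xi,\xi')$ from below by a positive number depending only on $K$. After decreasing $\eta$, \eqref{beta} therefore holds. By the Cauchy--Schwarz inequality,
$$
\big(\cL^{n_0}(\beta\Gamma)\big)^2\le\cL^{n_0}(\beta^2)\,\cL^{n_0}(\Gamma^2)\le(1-\eta'1_{\mathcal Z})\,\cL^{n_0}(\Gamma^2),\qquad\eta'=\eta'(K)>0 .
$$
Iterating $k$ times, we obtain sets $\mathcal Z_1,\dots,\mathcal Z_k$ of this form such that
\begin{equation}\label{prod}
\|\cL_{ib}^{kn_0}\psi\|_{L^2}^2\le\|\psi\|_\vartheta^2\int\prod_{j=1}^k\big(1-\eta'1_{\mathcal Z_j}(\sigma^{jn_0}\xi)\big)\,\dd m(\xi).
\end{equation}

\emph{Step 3: counting the cancellations.} Let the stopping word of $\sigma^{jn_0}\xi$ occupy the positions $[jn_0,e_j)$. Each $e_j$ is a stopping time for the filtration generated by $\xi_0,\xi_1,\dots$. For $(j+1)n_0\le e\le e_j+C_1K$, \eqref{D} gives
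$$
D(\xi_{(j+1)n_0}\dots\xi_{e-1})\ge c\,2^{n_0}D(\xi_{jn_0}\dots\xi_{e-1})\ge c\,2^{n_0}\Lambda^{-C_1K-1}\e/|b|>\e/|b|,
$$
provided $C_4$ is large. Thus $e_{j+1}>e_j+C_1K$, and the $j$-th factor in \eqref{prod} is determined by the symbols before position $e_{j+1}$.

Call $j$ good if the corresponding stopping word is good. Given the symbols before $e_j$, and if $j$ is good, the event $\sigma^{jn_0}\xi\in\mathcal Z_j$ has probability at least some $p_K>0$, because it prescribes at most $C_1K+1$ further symbols from a finite set. Conditioning successively, we bound the integral in \eqref{prod} by
$$
(1-p_K\eta')^{k/2}+m\{\text{more than $k/2$ indices $j\le k$ are not good}\}.
$$
If $k\ge C\log(2|b|)$, all the stopping words lie in $[0,N)$ with $N=2kn_0$. If $j$ is not good, then $jn_0$ or $e_j-1$ belongs to a heavy subword, and both positions are strictly increasing in $j$. Outside the event of Lemma~\ref{L:LD}, there are therefore at most $2N/K^2=4C_4k/K$ such indices. We now fix $K>8C_4$, large enough for that lemma. Then \eqref{prod} is exponentially small in $k$ for $k\ge C\log(2|b|)$. Since $\cL_{ib}$ is a contraction of $L^2$, the proposition follows.
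\end{proof}

\subsection{Proof of Theorem~\ref{T:abs}}

\paragraph{Step 1.} We show that, for some $s_0>0$ and every $\psi\in C^\vartheta$, the $L^2$-valued function $\sum_n\cL_s^n\psi$ extends meromorphically from $\re s>0$ to $\re s>-s_0$, with no pole other than $0$. We also show that its norm is at most $C|s|^C\|\psi\|_\vartheta$ for $|\re s|<s_0$, $|\im s|\ge2$.

Let $|b|\ge2$. On a disc of fixed small radius centred at $ib$, the analytic function $s\mapsto\cL_s^n\psi$ is bounded by $C^n\|\psi\|_\vartheta$. On the vertical diameter it obeys Proposition~\ref{P:dolg}. The two-constants theorem in each half-disc gives
$$
\|\cL_s^n\psi\|_{L^2}\le C|b|^Ce^{-\gamma n/2}\|\psi\|_\vartheta\qquad\text{for }\im s=b,\ |\re s|<s_0,
$$
with $s_0$ independent of $b$.

Let $0<|b|\le2$. If $e^{-ibR^+}\psi=\alpha\psi\circ\sigma$ with $|\psi|=|\alpha|=1$, then $\cL_{ikb}\psi^k=\alpha^k\psi^k$ for all $k$, contrary to Proposition~\ref{P:dolg}. So $\cL_{ib}$ has spectral radius less than $1$. Near $s=0$, the operator $(1-\cL_s)^{-1}$ is meromorphic by quasi-compactness. The claim follows after decreasing $s_0$.

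\paragraph{Step 2.} Let $\|\Phi\|_{C^1}=\|\Psi\|_{C^1}=1$, and let $\mathcal C(t)$ be the integral in \eqref{corr}. Following Pollicott~\cite{Pol85}, we split orbits at their returns. For $\re s>0$, the Laplace transform of $\mathcal C$ is
\begin{gather*}
\widehat{\mathcal C}(s)=J(s)+\frac1{\int R\,\dd m}\sum_{n\ge1}\int e^{-sR_n^+}(\mathsf A\circ\sigma^n)\,\mathsf B\,\dd m,\\
\mathsf A=e^{s\chi}\int_0^Re^{-st}\Phi(\phi^t\pi)\,\dd t,\qquad\mathsf B=e^{-s\chi}\int_0^Re^{st}\Psi(\phi^t\pi)\,\dd t .
\end{gather*}
The term $J$ accounts for pairs of times between the same two returns. By (H$_2$), it is analytic and bounded for $\re s>-s_0$, if $s_0$ is small.

Let $W=e^{t_0\ell(\omega_0)/8}$, so that $W\in L^8$. The Lipschitz constant of $\phi^t$ is at most $e^{Ct}$, and $\Phi,\Psi$ are bounded. Interpolating between these two facts, we find $\vartheta<1$ such that, for small $|\re s|$, the functions $\mathsf A,\mathsf B$ are bounded by $CW$ and change by at most $C(1+|s|)\vartheta^kW$ between sequences that agree in positions $-k,\dots,k$.

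It follows that $\mathsf A=\sum_{k\ge0}\mathsf A_k$, where $\mathsf A_k$ is analytic in $s$, depends only on positions $\ge-k$, and satisfies $|\mathsf A_k|\le C(1+|s|)\vartheta^kW$. By \eqref{gibbs}, the conditional expectation $\bar{\mathsf B}$ of $\mathsf B$ given the future satisfies $\|\cL_s\bar{\mathsf B}\|_\vartheta\le C(1+|s|)$. For each $k$,
$$
\sum_{n>k}\int e^{-sR_n^+}(\mathsf A_k\circ\sigma^n)\,\mathsf B\,\dd m=\int e^{-sR_k^+}(\mathsf A_k\circ\sigma^k)\sum_{n\ge0}\cL_s^n(\cL_s\bar{\mathsf B})\,\dd m .
$$
Moreover, $\|e^{-sR_n^+}\|_{L^4}\le e^{C|\re s|n}$. Hence, for small $s_0$, these expressions and the remaining terms with $n\le k$ are summable in $k$. By Step~1, $\widehat{\mathcal C}$ extends to $\re s>-s_0$ with polynomial growth and no pole other than $0$. The flow is ergodic and $\Phi$ has zero mean, so $s\widehat{\mathcal C}(s)\to0$ as $s\downarrow0$. Thus there is no pole at $0$ either.

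\paragraph{Step 3.} Convolve $\mathcal C1_{t\ge0}$ with a smooth approximate identity of width $\e$, and move the inversion contour to $\re s=-s_0/2$. Since $\mathcal C$ is Lipschitz, this gives $|\mathcal C(t)|\le C\e+C\e^{-C}e^{-s_0t/2}$ for $t\ge1$. Taking $\e=e^{-\gamma t}$ with small $\gamma$ proves \eqref{corr}.\qed

\section{Application to the Navier--Stokes system}\label{S:4}

\subsection{Formulation}

Let $L\subset\T^3$ be the union of the fixed-point sets of the rotations of order three in $G$. It consists of four disjoint circles, one of which is $\{x_1=x_2=x_3\}$, and $G$ acts freely on its complement. The following theorem requires no symmetry of $u$. It is proved in Sections~\ref{S:5} and~\ref{S:6}.

\begin{theorem}\label{T:robust}
There is $u_*\in\cX_G$ with the following property. Let $u$ be a smooth vector field that is tangent to $L$ and preserves a smooth probability volume $\vol$. If $u$ and $\vol$ are sufficiently $C^\infty$-close to $u_*$ and to the normalized Lebesgue measure, then the flow of $u$ satisfies \eqref{chaos} and \eqref{corr}.
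\end{theorem}

By mollification, \eqref{corr} for the Lebesgue measure implies \eqref{mix}, with a smaller $\gamma$.

\begin{corollary}\label{C:codim}
There is a neighbourhood $\mathcal V$ of $u_*$ in the space of all smooth divergence-free fields, and a smooth map $\Xi:\mathcal V\to\R^{32}$ with surjective differential and $\Xi(u_*)=0$, such that \eqref{chaos} and \eqref{mix} hold whenever $\Xi(u)=0$.
\end{corollary}

\begin{proof}
By \eqref{local} below, $L$ consists of $16$ hyperbolic zeros of $u_*$ and $16$ orbits. Each of these orbits is a branch of the one-dimensional unstable manifold of one zero and of the one-dimensional stable manifold of another. Choose a small disc transverse to each orbit, and let $\Xi(u)$ list the differences between the points where the two perturbed branches meet it. A divergence-free perturbation supported just upstream of one disc displaces the unstable branch in any prescribed transverse direction, so the differential is onto.

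If $\Xi(u)=0$, the perturbed branches and zeros form a smooth invariant link $C^\infty$-close to $L$. A diffeomorphism close to the identity takes it to $L$, and Theorem~\ref{T:robust} applies to the images of $u$ and of the Lebesgue measure.
\end{proof}

\subsection{Proof of the Main Theorem}

\paragraph{Step 1.} At a point of $L$, an equivariant field is fixed by a rotation of order three, so it is tangent to $L$. Theorem~\ref{T:robust} thus applies to a neighbourhood $\cU_0$ of $u_*$ in $\cX_G$. We set $\cU=\bigcup_{c>0}c\,\cU_0$. Truncation of Fourier series to $|k|\le N$ preserves $\cX_G$ and converges in $C^\infty$ as $N\to\infty$. Hence trigonometric polynomials are dense in every open subset of $\cX_G$.

\paragraph{Step 2.} Let $c_0>0$ be a small absolute constant, let $\Pi$ be the Leray projection, and put
$$
\mathcal F_\nu:=\big\{-\nu\Delta u+\Pi\langle u,\nabla\rangle u\ :\ u\in\cU,\ \|u\|_{C^1}<c_0\nu\big\}.
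$$
At each such $u$, the linearization of the stationary equation is injective by the energy estimate, and it is Fredholm of index zero from $H^{k+2}$ to $H^k$ in the equivariant class. By the inverse function theorem and elliptic regularity, $\mathcal F_\nu$ is open in $\cX_G$.

Let $v$ be a global smooth solution for the force corresponding to $u$, and let $w=v-u$. The energy estimate gives $\int_0^\infty\|\nabla w\|_{L^2}^2\,\dd t<\infty$, so $\|\nabla w\|_{L^2}\le c_0\nu$ at some time. From that time on, the standard inequality
$$
\frac{\dd}{\dd t}\|\nabla w\|_{L^2}^2+\nu\|\Delta w\|_{L^2}^2\le C\nu^{-3}\|\nabla w\|_{L^2}^6+C\nu^{-1}\|u\|_{C^1}^2\|\nabla w\|_{L^2}^2
$$
shows that $\|\nabla w\|_{L^2}\le Ce^{-\nu t/4}$. It also gives global existence for data near $u$. By parabolic smoothing, $\|w(t)\|_{C^1}\le Ce^{-\nu t/4}$.

\paragraph{Step 3.} Let $\phi_u^t$ and $\phi_v^t$ be the two Lagrangian flows, and let $\kappa=\|\nabla u\|_\infty\le\nu/40$. We have $|D\phi_u^{\pm t}|\le e^{\kappa t}$ and $|D^2\phi_u^t|\le Ce^{3\kappa t}$. The maps $h_t=\phi_u^{-t}\circ\phi_v^t$ form the flow of the pull-back of $w(t)$ by $\phi_u^t$, whose $C^1$ norm is at most $Ce^{5\kappa t-\nu t/4}$. This is integrable in time. So $h_t$ and $h_t^{-1}$ are volume-preserving and bounded in $C^1$, and $h_t$ converges to a volume-preserving homeomorphism $h$, with $|h_t-h|\le Ce^{\kappa t-\nu t/4}$.

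Since $\rho\circ(\phi_v^t)^{-1}=(\rho\circ h_t^{-1})\circ\phi_u^{-t}$, the estimate \eqref{mix} for $u$ implies that for $v$, with the same $\gamma$. Finally, $D_x\phi_v^t=D\phi_u^t(h_tx)\,D_xh_t$ and
$$
|D\phi_u^t(h_tx)-D\phi_u^t(hx)|\le Ce^{4\kappa t-\nu t/4}\to0 .
$$
Thus \eqref{chaos} holds for $v$ with the same exponent as for $u$.\qed

\section{Construction of the model flow}\label{S:5}

\subsection{The complement of the axes}

Let $\mathsf M=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. From now on, $(x,y)$ are orthonormal coordinates on $\R^2$ in which $\mathsf M=\operatorname{diag}(\lambda_0,\lambda_0^{-1})$, with $\lambda_0=(3+\sqrt5)/2$. Let
$$
N_0=\big((\R^2\setminus\Z^2)/\Z^2\times\R\big)\big/\big((p,t)\sim(\mathsf Mp,t-1)\big).
$$
The suspension field $\p_t$ preserves $\dd x\wedge\dd y\wedge\dd t$. Near the puncture, we use coordinates $(r,\theta,t)$ defined by $re^{i\theta}=\lambda_0^tx+i\lambda_0^{-t}y$, $t\in\R/\Z$. In them the suspension flow is
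\begin{equation}\label{floq}
\dot r=(\log\lambda_0)\,r\cos2\theta,\qquad\dot\theta=-(\log\lambda_0)\sin2\theta,\qquad\dot t=1 .
\end{equation}
We need three classical facts.
\begin{itemize}
\item[(T1)] The quotient $\T^3/G$ is $S^3$, and $L/G$ is the figure-eight knot~\cite{Dun88}.
\item[(T2)] The complement of this knot is diffeomorphic to $N_0$; see, e.g.,~\cite{BW83}.
\item[(T3)] Every self-homeomorphism of the exterior of a non-trivial knot preserves the meridian up to sign~\cite{GL89}.
\end{itemize}
Let $\mathsf T=\R^2/2\Z^2$, $P=\Z^2/2\Z^2$, and $B=\mathsf M^3$. Since $B\equiv\mathrm{Id}$ modulo $2$, it fixes the four points of $P$. Its eigenvalues are $\lambda^{\pm1}$, where $\lambda=\lambda_0^3>17$. Let
$$
N=\big((\mathsf T\setminus P)\times\R\big)\big/\big((p,t)\sim(Bp,t-3)\big).
$$

\begin{lemma}\label{L:top}
There is a diffeomorphism $\T^3\setminus L\to N$ taking $G$ to the deck group of the covering $N\to N_0$, such that $z=re^{2\pi it/3}$ and $\theta$ extend to smooth tubular coordinates near each component of $L$.
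\end{lemma}

\begin{proof}
The meridian of $N_0$ generates $H_1(N_0)=\Z$. So, up to sign, its class on a peripheral torus is that of the $t$-circle plus $n$ times the $\theta$-circle. The matrix $\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$ commutes with $\mathsf M$ and has determinant $-1$. It induces a diffeomorphism of $N_0$ that preserves the class of the $t$-circle and reverses that of the $\theta$-circle. By (T3), $n=0$.

By (T1) and (T2), the exterior of a $G$-invariant tubular neighbourhood of $L$, divided by $G$, is diffeomorphic to $N_0\setminus\{r<r_1\}$. After an isotopy, this diffeomorphism is affine on the boundary torus, and it sends meridians to $t$-circles. Extend it radially to the punctured tubes.

Then $\T^3\setminus L$ is a connected regular covering of $N_0$ with group $A_4$, in which the meridian has order three. The fundamental group of the fibre is the commutator subgroup of $\pi_1(N_0)$, so it maps onto $[A_4,A_4]=(\Z/2)^2$. The fibre therefore lifts to its mod $2$ homology covering $\mathsf T\setminus P$, and the monodromy is a lift $p\mapsto Bp+k$ of $\mathsf M^3$. The cube of the meridian lifts to a closed curve, so this map fixes a point of $P$. Hence $k=0$ modulo $2\Z^2$, and the covering is $N$.

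Finally, let $(z',s)$ be Euclidean tubular coordinates near a component of $L$. The identification of tori is affine and preserves meridians. Up to constants, it reads $\theta=\pm s$ and $z=z'e^{ijs}$ or $z=\bar z'e^{ijs}$, with $j\in\Z$.
\end{proof}

By \eqref{floq}, in the coordinates $(z,\theta)$ the suspension flow becomes
\begin{equation}\label{local}
\dot z=\Big((\log\lambda_0)\cos2\theta+\frac{2\pi i}3\Big)z,\qquad\dot\theta=-(\log\lambda_0)\sin2\theta .
\end{equation}
Its invariant volume $r\,\dd r\,\dd\theta\,\dd t$ is a constant multiple of $\dd\re z\,\dd\im z\,\dd\theta$. Thus $\p_t$ extends to a smooth $G$-equivariant field on $\T^3$, preserving a smooth positive $G$-invariant volume. Its zeros are the points $z=0$, $\theta\in\frac\pi2\Z$.

\subsection{A time change}

The operator $\p_x\p_y$ is well defined on $N_0$. Choose a periodic orbit in $N_0$ and a smooth function $\varrho_*>0$, equal to $1$ outside a compact set, such that $\p_x\p_y\varrho_*$ is non-negative and not identically zero on that orbit. For instance, add to $1$ the product of $xy$ and a non-negative bump, in a small chart centred on the orbit. Lift $\varrho_*$ to $\T^3$.

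The field $\varrho_*^{-1}\p_t$ preserves the volume $\varrho_*\,\dd x\,\dd y\,\dd t$. Moser's argument~\cite{Mos65}, carried out with a $G$-invariant metric, gives an equivariant diffeomorphism taking this volume to a multiple of the Lebesgue measure. It preserves $L$. We let $u_*\in\cX_G$ be the image of $\varrho_*^{-1}\p_t$, and transport all coordinates accordingly.

The return map of $u_*$ to $\{t=0\}$ is $B$, and the flux is a constant multiple of $\dd x\,\dd y$. The return time $\tau_*$ is smooth on $\mathsf T$. By construction, there is a periodic orbit $\mathcal O$ of $B$ such that
\begin{equation}\label{anosov}
\sum_{p\in\mathcal O}\p_x\p_y\tau_*(p)>0 .
\end{equation}

\section{Verification of the hypotheses}\label{S:6}

Let $(u,\vol)$ be as in Theorem~\ref{T:robust}. Its neighbourhood will be decreased finitely many times. The constants in Lemmas~\ref{L:dist} and~\ref{L:add} are uniform in it.

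\subsection{The return map}

Replace each point of $P$ by its circle of directions. This gives a compact surface $\Sigma$, with polar coordinates $(r,\theta)$, $r\ge0$, near the boundary. Similarly, blow up $\T^3$ along $L$, using the coordinates $(r,\theta,t)$.

Since $u$ is tangent to $L$, its $z$-component vanishes at $z=0$. So $u$ lifts to a smooth field on the blow-up, tangent to the boundary and depending continuously on $u$. For $u_*$ we have $\dot t>0$ everywhere, including on the boundary, and this persists. Hence the return map $f$ to $\{t=0\}$ is a diffeomorphism of $\Sigma$ that is $C^\infty$-close to $B$. The return time $\tau$ is smooth and positive on $\Sigma$. The map $f$ preserves the flux $\varrho\,\dd x\,\dd y$, where $\varrho$ is smooth and positive on $\Sigma$.

On each boundary circle, $B$ has four hyperbolic saddles, at $\theta\in\frac\pi2\Z$. They persist, together with their invariant curves transverse to the boundary. After conjugating by a diffeomorphism of $\Sigma$ that is $C^\infty$-close to the identity and supported near the boundary, we may assume that these curves are the rays $\theta\in\frac\pi2\Z$. In coordinates centred at a point of $P$, we then have
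\begin{equation}\label{normal}
f(x,y)=\big(\lambda xe^{\alpha_1},\ \lambda^{-1}ye^{\alpha_2}\big),
\end{equation}
where $\alpha_1,\alpha_2$ are smooth and $C^\infty$-small functions of $(r,\theta)$. Let $O$ be the union of the four squares $\{|x|,|y|<r_0\}$, with $r_0$ fixed so small that \eqref{normal} holds on $O\cup f^{\pm1}(O)$.

By \eqref{normal}, $Df-B$ is uniformly small in the flat metric. So $f$ is a homeomorphism of $\mathsf T$, Lipschitz-close to $B$, and we use the same letter for its lift to $\R^2$. It preserves a narrow horizontal cone and expands the $x$-component of vectors in it by at least $\lambda'$, where $\lambda'<\lambda$ is as close to $\lambda$ as we wish. The same holds for $f^{-1}$ and a vertical cone.

Consequently, for any $n\ge1$ and $(X,Y)\in\R^2$, there is a unique orbit $p_0,\dots,p_n$ with $y(p_0)=Y$ and $x(p_n)=X$. We call $(X,Y)$ its \emph{cross coordinates} and set
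$$
x^-=x(p_0),\qquad y^+=y(p_n),\qquad T=\sum_{j<n}\tau(p_j),\qquad J=\p_Xx^- .
$$
The cone conditions give
\begin{equation}\label{quarter}
|\p_Xx^-|+|\p_Yx^-|\le\tfrac14,\qquad|\p_Xy^+|+|\p_Yy^+|\le\tfrac14,\qquad0<J\le(\lambda')^{-n}.
\end{equation}
In cross coordinates, the flux is $\mathsf m\,\dd X\dd Y$, where
\begin{equation}\label{flux}
\mathsf m=\varrho(p_0)\,J=\varrho(p_n)\,\p_Yy^+ .
\end{equation}

\begin{lemma}\label{L:dist}
At every orbit with $p_0,p_n\notin O$, the derivatives of orders one to three of $x^-$, $y^+$, $T$ and $\log J$ with respect to $(X,Y)$ are bounded independently of the orbit and of $n$.
\end{lemma}

\begin{proof}
Cut the orbit into \emph{steps}. A step is either a single iteration starting outside $O$, or a \emph{passage}, from a point where the orbit enters $O$ to the next point outside $O$.

\emph{Step 1.} We prove the bounds, up to order four, for a single step. Only passages need an argument. A passage lies in an open quadrant, since an orbit on an axis stays in $O$ for all future or all past times. In the coordinates $\hat x=\log|x|$, $\hat y=\log|y|$, the map \eqref{normal} is a translation plus $(\alpha_1,\alpha_2)$, and
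$$
\p_{\hat x}=r\cos^2\theta\,\p_r-\tfrac12\sin2\theta\,\p_\theta,\qquad\p_{\hat y}=r\sin^2\theta\,\p_r+\tfrac12\sin2\theta\,\p_\theta .
$$
So every derivative of positive order in $(\hat x,\hat y)$ of $\alpha_1$, $\alpha_2$ or $\tau$ is $O(r+|\sin2\theta|)$. For $\alpha_1,\alpha_2$, the implied constant is small.

Along a passage, $|x|$ grows and $|y|$ decreases geometrically, and $|\sin2\theta|\le2\min(|x/y|,|y/x|)$. Hence $\sum_j(r_j+|\sin2\theta_j|)\le C$. By the chain rule and the discrete Gronwall inequality, the whole passage has derivative close to the identity in the coordinates $(\hat x,\hat y)$. Its higher derivatives, and the derivatives of its total time, are bounded.

By the implicit function theorem, the initial $\hat x$, the final $\hat y$ and the time have bounded derivatives as functions of the final $\hat x$ and the initial $\hat y$. The derivative of the initial $\hat x$ with respect to the final one is close to $1$. Since the initial $|y|$ and the final $|x|$ are comparable to $r_0$, the required bounds follow.

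\emph{Step 2.} Let $(x_i,y_i)$, $0\le i\le l$, be the endpoints of the steps. They solve
$$
x_{i-1}=P_i(x_i,y_{i-1}),\qquad y_i=Q_i(x_i,y_{i-1}),\qquad y_0=Y,\quad x_l=X,
$$
where $P_i,Q_i$ are the functions $x^-,y^+$ of the $i$-th step. Let $\epsilon_i=2^{-i}+2^{i-l}$. By \eqref{quarter}, the linearization of the right-hand sides has norm at most $1/2$ for the norm $\max_i\epsilon_i^{-1}\max(|x_i|,|y_i|)$. Differentiating the system repeatedly in $(X,Y)$ produces the same linear operator, with sources that are products of lower derivatives. By induction, all derivatives of $(x_i,y_i)$ of orders one to three are $O(\epsilon_i)$. Since $\sum_i\epsilon_i\le4$, this proves the assertion for $x^-$, $y^+$ and $T$.

The slopes $\varsigma_i=\p_Xy_i/\p_Xx_i$ satisfy $\varsigma_0=0$, $|\varsigma_i|\le1/4$, and
$$
\varsigma_i=\p_xQ_i+\frac{\p_yQ_i\,\p_xP_i\,\varsigma_{i-1}}{1-\p_yP_i\,\varsigma_{i-1}},\qquad\log J=\sum_{i=1}^l\log\frac{\p_xP_i}{1-\p_yP_i\,\varsigma_{i-1}} .
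$$
The recursion contracts $\varsigma$ by a factor less than $1/4$, so the same induction shows that the derivatives of $\varsigma_i$ are $O(\epsilon_i)$. The assertion for $\log J$ follows.
\end{proof}

\subsection{Coding: Hypotheses (H$_1$) and (H$_2$)}

Since $f$ is Lipschitz-close to $B$, there is a homeomorphism $h$ of $\mathsf T$, uniformly close to the identity, with $f\circ h=h\circ B$; see~\cite{Pug69}. Independently of $u$, fix a Markov partition for $B$ into very small rectangles with sides parallel to the axes. Choose one of them, $\cY_0$, and a closed square $Q$ with the same centre, disjoint from $\bar O$, such that $\cY_0$ lies in the interior of $\frac12Q$. We move the origin to this centre and put $\cY=h(\cY_0)\subset\frac12Q$.

Let $\cA$ be the infinite set of first-return paths from $\cY_0$ to itself in the transition graph, and let $n(a)$ be the length of $a$. The graph is irreducible with spectral radius $\lambda$. So there are at most $C\lambda_1^n$ paths of length $n$ avoiding $\cY_0$, for some $\lambda_1<\lambda$, and we may assume that $\lambda'>\lambda_1$.

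By horizontal expansion and Fubini's theorem, the points with a given $f$-itinerary of length $n$ have area at most $C(\lambda')^{-n}$. Hence almost every point visits $\cY$ infinitely often in both directions of time. The images under $h$ of the sides of the rectangles lie on Lipschitz graphs, by the cone conditions, so they have zero area. We thus obtain an almost everywhere bijective coding $\pi:\Omega\to\cY$ of the first return map. Let $m$ correspond to the normalized flux on $\cY$, and let $R$ be the first return time of the flow. Then $\vol$ is the image of the normalized measure $m\otimes\dd t$.

A non-empty word $w$ determines a number $n(w)$ of iterations and a lattice translate of $Q$ in which they end. Translating the endpoint back to $Q$, we obtain functions $x_w^-,y_w^+,T_w,J_w,\mathsf m_w$ of $(X,Y)\in Q$. By \eqref{quarter}, both endpoints of the orbit lie in $Q$, so Lemma~\ref{L:dist} applies.

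For the map $B$, the cross coordinates of the cylinder of $w$ fill $\cY_0$. As $h$ is close to the identity, for $f$ they fill a set that contains $\frac12\cY_0$ and is contained in $Q$. By \eqref{flux} and Lemma~\ref{L:dist},
\begin{equation}\label{mu}
\mu(w)\asymp\mathsf m_w\asymp J_w\asymp\p_Yy_w^+\qquad\text{on }Q .
\end{equation}
In particular, $\mu(w)\le C(\lambda')^{-n(w)}$. Together with $\lambda'>\max(4,\lambda_1)$ and $R\asymp n(\omega_0)$, this gives (H$_2$).

By \eqref{quarter}, sequences that agree in positions $-k,\dots,k$ have images under $\pi$ at distance $O(4^{-k})$. Since $\nabla T_a$ is bounded, both $\pi$ and $R$ are locally H\"older.

It remains to check that $m$ is Gibbs. As $w$ runs through the prefixes of $\xi$, the functions $x_w^-(X,\cdot)$ converge to a function $\gamma_\xi$. Its graph contains all the points $\pi(\zeta|\xi)$. These functions are bounded in $C^2$, and $\|\gamma_\xi-\gamma_{\xi'}\|_\infty\le C4^{-|\xi\wedge\xi'|}$. By interpolation, $\|\gamma_\xi-\gamma_{\xi'}\|_{C^1}\le C2^{-|\xi\wedge\xi'|}$. Let $e^{\varphi(\omega)}$ be the derivative of the first return map along this graph, in the coordinate $y$. For $\omega=(\zeta|\xi)\in[w]$, the chain rule gives
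$$
e^{\varphi_{|w|}(\omega)}=\frac{\p_Yy_w^+}{1-\p_Xy_w^+\cdot\gamma'_{\sigma^{|w|}\xi}(y_w^+)} ,
$$
evaluated at the cross coordinates of the orbit. The case $|w|=1$ shows that $\varphi$ is locally H\"older. The general case and \eqref{mu} show that $e^{\varphi_{|w|}}\asymp\mu(w)$. This proves (H$_1$).

\subsection{The twist: Hypothesis (H$_3$)}

For a non-empty word $w$, define
$$
S_w:=\frac{\p_X\p_YT_w}{\mathsf m_w},\qquad I(w):=S_w(Q).
$$
By Lemma~\ref{L:dist}, $\|S_w\|_{C^1}\le C/\mu(w)$. For an orbit with word $w=w_1w_2$, let $(x_*,y_*)\in Q$ be its position between $w_1$ and $w_2$, viewed as a function of $(X,Y)$.

\begin{lemma}\label{L:add}
We have $S_w(X,Y)=S_{w_1}(x_*,Y)+S_{w_2}(X,y_*)+\mathcal E(X,Y)$, where $\|\mathcal E\|_{C^1}\le C_0$.
\end{lemma}

\begin{proof}
Write $\mathsf a=x_{w_2}^-$, $\mathsf c=y_{w_1}^+$, and $\mu_i=\mu(w_i)$. Then $x_*=\mathsf a(X,y_*)$ and $y_*=\mathsf c(x_*,Y)$. With $\mathsf d=1-\mathsf a_y\mathsf c_x\in[\frac{15}{16},\frac{17}{16}]$,
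\begin{equation}\label{junction}
\p_X(x_*,y_*)=\frac{\mathsf a_X}{\mathsf d}\,(1,\mathsf c_x),\qquad\p_Y(x_*,y_*)=\frac{\mathsf c_Y}{\mathsf d}\,(\mathsf a_y,1).
\end{equation}
By Lemma~\ref{L:dist} and \eqref{flux}, $\mathsf a_X/\mu_2$ and $\mathsf c_Y/\mu_1$ are bounded in $C^2$. The first expression in \eqref{junction} depends on $Y$ only through $(x_*,y_*)$ and through $\mathsf c_x$, and $\mathsf c_{xY}/\mu_1$ is bounded in $C^1$. Hence the $C^1$ norms of $\p_X(x_*,y_*)$, $\p_Y(x_*,y_*)$ and $\p_X\p_Y(x_*,y_*)$ are $O(\mu_2)$, $O(\mu_1)$ and $O(\mu_1\mu_2)$ respectively.

Differentiating $T_w=T_{w_1}(x_*,Y)+T_{w_2}(X,y_*)$, we get
\begin{align*}
\p_X\p_YT_w={}&(T_{w_1})_{xY}\,\p_Xx_*+(T_{w_2})_{Xy}\,\p_Yy_*\\
&+(T_{w_1})_{xx}\,\p_Xx_*\p_Yx_*+(T_{w_1})_x\,\p_X\p_Yx_*+(T_{w_2})_{yy}\,\p_Xy_*\p_Yy_*+(T_{w_2})_y\,\p_X\p_Yy_* .
\end{align*}
The second line is $O(\mu_1\mu_2)$ in $C^1$. Invariance of the flux gives $\mathsf m_w=\mathsf m_{w_1}\p_Xx_*=\mathsf m_{w_2}\p_Yy_*$. Dividing by $\mathsf m_w$ proves the lemma.
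\end{proof}

This proves \eqref{add}. By \eqref{junction}, $|\p_Xx_*|\le1/2$. Taking for $w_2$ a single symbol $a$, we get
$$
\sup|\p_XS_{w_1a}|\le\tfrac12\sup|\p_XS_{w_1}|+C/\mu(a).
$$
The symmetric inequality holds for $\p_YS_{aw_2}$. Iterating both yields \eqref{osc}.

To find $w_*$, consider first $u=u_*$. Then $f=B$ is linear, and $S_w$ is a fixed positive multiple of $\sum_{j<n(w)}\p_x\p_y\tau_*(p_j)$. Take words that follow the itinerary of $\mathcal O$ for $k$ periods, with a bounded number of further iterations to leave and rejoin $\cY_0$. Their orbits are exponentially close to $\mathcal O$ away from the two ends. By \eqref{anosov}, $S_w\ge ck-C$ on $Q$. Fix such a word $w_*$ with $S_{w_*}\ge C_0+2$. The function $S_{w_*}$ depends continuously on $(u,\vol)$, while $C_0$ is uniform. So $S_{w_*}\ge C_0+1$ in a smaller neighbourhood, and (H$_3$) holds.

\subsection{The temporal distance: Hypothesis (H$_4$)}

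The cylinders $\pi([a])$ are closed vertical strips in $\cY$, and their images under the first return map are closed horizontal strips. Each strip meets at most two others of the same kind. We can therefore choose $a_0,a_1$ with disjoint vertical strips and disjoint horizontal strips.

Let $v$ be a non-empty word of length $k$. Denote by $(X(\zeta,\xi),Y(\zeta,\xi))$ the cross coordinates of the part of the orbit of $(\zeta|v\xi)$ that corresponds to $v$.

Changing $\zeta$ moves the final point of this part along the graph of $\gamma_\xi$. By \eqref{quarter} and \eqref{mu}, it moves by $O(\mu(v))$. Since all the functions $\nabla T_w$ are uniformly bounded, the total change of all subsequent return times is $O(\mu(v))$ as well. Symmetrically, changing $\xi$ changes the initial point, and the sum of any number of preceding return times, by $O(\mu(v))$. Thus, with $\bar\xi=a_0a_0\dots$, $X(\xi):=X(\bar\zeta,\xi)$ and $Y(\zeta):=Y(\zeta,\bar\xi)$,
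$$
R_k(\zeta|v\xi)=T_v\big(X(\xi),Y(\zeta)\big)+O(\mu(v)).
$$

Let $|w|=n$. Since $\chi(\bar\zeta|\cdot)=0$, we have
$$
R_n^+(wv\xi)=R_n(\bar\zeta|wv\xi)+\chi(\bar\zeta w|v\xi).
$$
By the remarks above, the first term changes by $O(\mu(v))$ when $\xi$ changes, and the second equals $R_k(\bar\zeta w|v\xi)-R_k(\bar\zeta|v\xi)+O(\mu(v))$. We conclude that
\begin{equation}\label{key}
R_n^+(wv\xi)-R_n^+(wv\xi')=\int_{X(\xi')}^{X(\xi)}\int_{Y(\bar\zeta)}^{Y(\bar\zeta w)}S_v\,\mathsf m_v\,\dd Y\dd X+O(\mu(v)).
\end{equation}
By \eqref{mu}, this implies \eqref{up}. For empty $v$, \eqref{up} follows from the bounds on $\nabla T_w$ and $\chi$.

Now subtract \eqref{key} for $w=w_0$ from \eqref{key} for $w=w_1$, with $\xi\in[a_0]$ and $\xi'\in[a_1]$. The result is the integral of $S_v\mathsf m_v$ over a rectangle, plus $O(\mu(v))$. The numbers $X(\xi),X(\xi')$ are abscissas of points of two disjoint vertical strips, lying on one graph of slope at most $1/4$. So they differ by at least some $c>0$. The same holds for $Y(\bar\zeta w_0)$ and $Y(\bar\zeta w_1)$. If $\min|I(v)|>0$, then $S_v$ has constant sign and \eqref{low} follows. Otherwise \eqref{low} is trivial. This proves (H$_4$).

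\subsection{Proof of Theorem~\ref{T:robust}}

Theorem~\ref{T:abs} gives \eqref{corr}. In particular, the flow is ergodic, so by Kingman's theorem the limit in \eqref{chaos} exists and is almost everywhere constant. Almost every $p\in\cY$ returns to $\cY$ infinitely often. At a return after $n$ iterations of $f$, the elapsed time is $t\le n\max\tau$. The section is uniformly transverse to the flow on $Q$, so $|D_p\phi^t|\ge c|D_pf^n|\ge c(\lambda')^n$. The growth rate is constant along orbits, and the orbits through $\cY$ have full volume. Hence $\lambda_+\ge\log\lambda'/\max\tau>0$.\qed

\end{document}
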